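\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sH}{\mathsf{H}}

\title{On the Existence of Lopsided Equilibria of a Collisionless Self-Gravitating System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies the shapes that an isolated galaxy in static equilibrium can take, as described by the gravitational Vlasov--Poisson system. It has been asked whether such an equilibrium must have three orthogonal mirror planes, and an equatorial plane is known to be forced when the distribution function depends only on the energy and the axial angular momentum. It is shown here that neither an equatorial plane nor a center of symmetry is necessary. Every compactly supported isotropic sphere is proved to be a uniform limit of static, compactly supported equilibria, with bounded distribution function and continuously differentiable density, whose only symmetries are the isometries that fix an axis pointwise. The equilibria are obtained by changing the distribution function on a small invariant set bounded by KAM tori. The density of this patch is shown to lose at most two derivatives with respect to the potential, which the Poisson equation restores. Finally, the scope and the limitations of the construction are discussed.
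\end{abstract}

\section{Introduction}
Since the work of Jeans and Eddington, galaxies have been modeled as clouds of stars that move without collisions in the gravitational field they create together \cite{BT}. The resulting equations form the Vlasov--Poisson system, and a basic question is which shapes its equilibria can have. For a barotropic fluid the answer is restrictive. By Lichtenstein's theorem, a static star is a sphere and a rotating star has an equatorial plane of symmetry \cite{Lich}. A collisionless system has no scalar pressure and is less constrained.

The classical construction of equilibria has two steps. \emph{First}, the potential is frozen, and the distribution function is taken to be a function of the integrals of motion of a single star. \emph{Second}, the Poisson equation is solved for the potential. Functions of the energy $E$ give spheres, by the moving plane method \cite{GNN}. Functions of $E$ and the axial angular momentum $L$ give the axisymmetric equilibria of Rein \cite{Rein}, Rein and Guo \cite{RG}, Schulze \cite{Schulze}, and Strauss and Wu \cite{SW}. An, Evans and Sanders \cite[Th.~6]{AES} observed that self-consistent models of this kind are automatically symmetric about an equatorial plane. Schwarzschild's numerical method \cite{Schw} superposes individual orbits instead, and Kandrup \cite{Kandrup} formulated it in terms of arbitrary invariant sets. It has produced many triaxial models, which have three orthogonal mirror planes. Lopsided orbits and models have also been studied for galactic nuclei with a central black hole \cite{Tremaine,ST}.

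These works leave open whether the symmetry of the known examples is a law. Following a question raised by Tremaine in 1993, An, Evans and Sanders note that all known isolated static equilibria have at least the three mirror planes of a triaxial body. They ask whether equilibria with fewer symmetries exist, and they suspect that the answer is negative \cite[Secs.~1 and 6]{AES}. To our knowledge, no published work rigorously constructs an isolated static equilibrium that lacks an equatorial plane or a center of symmetry.

The aim of this paper is to construct such equilibria, arbitrarily close to any compactly supported isotropic sphere. They are axisymmetric, but their northern and southern halves differ. In particular, they do not have three orthogonal mirror planes.

The idea comes from a different subject. In their analysis of a mean field model of the neocortex, Shirani, Haddad and de la Llave \cite[Sec.~7.2]{SHL}, building on Efendiev and Zelik \cite{EZ}, freeze the field of a coupled ODE--PDE system. The remaining equations decouple, so that an equilibrium can be switched to another value on a small set. Since the field equation is smoothing, the switched state can be corrected to an exact, discontinuous equilibrium. In our setting the decoupled equations are those of the individual stars, and the small set is a bundle of lopsided orbits. The new difficulty is that this set must be invariant, so it moves with the field, and it does so with a loss of derivatives. Jumps across KAM tori have been used before in plasma equilibria \cite{BL,ELP}. Our way of handling the loss follows H\"ormander's dyadic form of the Nash--Moser method \cite{Hor}.

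Section~\ref{sec:notation} fixes the notation and recalls two analytical tools, and Section~\ref{sec:model} describes the model. Section~\ref{sec:core} determines how the main body of the galaxy responds to a weak external field. In Section~\ref{sec:orbit} we find a lopsided elliptic periodic orbit outside this body. In Section~\ref{sec:patch} we surround the orbit by an invariant patch and estimate its density. The main result, Theorem~\ref{th:main}, is proved in Section~\ref{sec:main} and discussed in Section~\ref{sec:discussion}.

\section{Notation and Preliminaries}\label{sec:notation}
For $x=(x_1,x_2,z)\in\R^3$ we write $r=|x|$ and $R=(x_1^2+x_2^2)^{1/2}$. The symbol $P_\ell$ stands for the Legendre polynomial $P_\ell(z/r)$, and
\[
U[\rho](x):=-\int\frac{\rho(x')}{|x-x'|}\,dx'
\]
is the Newtonian potential of $\rho$. We set $\T:=\R/2\pi\mathbb Z$. The norm of $C^k$ is $|\cdot|_k$, and that of the Sobolev space $H^k$ is $\|\cdot\|_k$. The push-forward of a function $u$ by a map $Y$ into the plane is defined by $\int F\,Y_*u=\int (F\circ Y)\,u$ for all test functions $F$.

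We use the tame Fr\'echet spaces of Hamilton \cite{Ham}, namely spaces of smooth functions on compact manifolds, possibly with boundary. A continuous map $\mathcal B$ between such spaces is \emph{tame} if each point has a neighborhood on which $|\mathcal B(a)|_k\le C_k(1+|a|_{k+k_0})$ for a fixed $k_0$ and all large $k$. It is \emph{smooth tame} if it is smooth and all its derivatives are tame. Products, derivatives, compositions and inverses of diffeomorphisms are smooth tame operations \cite[Part~II]{Ham}.

\begin{theorem}[Implicit function theorem with quadratic error {\cite[Th.~III.3.3.1]{Ham}}]\label{th:Hamilton}
Let $\mathcal A(a,u)$ be a smooth tame map, defined on a neighborhood of $(a_0,u_0)$, with $\mathcal A(a_0,u_0)=0$. Suppose that there are smooth tame maps $\mathcal V(a,u)h$, linear in $h$, and $\mathcal Q(a,u)\{h,h'\}$, bilinear in $(h,h')$, such that
\[
D_u\mathcal A(a,u)\,\mathcal V(a,u)h=h+\mathcal Q(a,u)\{\mathcal A(a,u),h\}.
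\]
Then there is a smooth tame map $\mathcal B$, defined near $a_0$, such that $(a,\mathcal B(a))$ lies in the given neighborhood and $\mathcal A(a,\mathcal B(a))=0$.
\end{theorem}

\begin{lemma}[Dyadic summation]\label{lem:dyadic}
Let $m\ge1$. If functions $u_j$ on $\R^2$ satisfy $\|u_j\|_0\le c_j2^{-jm}$ and $\|u_j\|_{m+1}\le c_j2^{j}$ for $j\ge0$, then $\|\sum_ju_j\|_m^2\le C\sum_jc_j^2$.
\end{lemma}
\begin{proof}
The $i$th Littlewood--Paley block of $u_j$ has $H^m$ norm at most $Cc_j\min\{2^{(i-j)m},2^{j-i}\}\le Cc_j2^{-|i-j|}$. Sum over $j$ and apply Young's inequality for sequences.
\end{proof}

\section{Model Description}\label{sec:model}
The stationary Vlasov--Poisson system for the distribution function $f(x,v)$ is
\begin{equation}\label{eq:VP}
v\cdot\nabla_xf-\nabla\phi\cdot\nabla_vf=0,\qquad \phi=U[\rho],\qquad \rho(x)=\int f(x,v)\,dv .
\end{equation}

\begin{definition}[Static equilibrium]
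A \emph{static equilibrium} is a nonnegative, compactly supported function $f\in L^\infty(\R^6)$ such that $f(x,-v)=f(x,v)$, $\rho\in C^1(\R^3)$, and \eqref{eq:VP} holds in the sense of distributions. Its \emph{symmetry group} is the group of isometries of $\R^3$ that preserve $\rho$.
\end{definition}

\begin{definition}[Isotropic sphere]
An \emph{isotropic sphere} is a nonzero static equilibrium of the form $f_0=\Phi(E_0-\frac12|v|^2-\phi_0(r))$, where $\Phi$ is continuous, vanishes on $(-\infty,0]$, and is positive on $(0,\infty)$.
\end{definition}

The King models and the polytropes $\Phi(y)=y_+^k$, $0<k<7/2$, are examples \cite{BT}. We fix an isotropic sphere and rescale it to have mass one. Let $r_0$ be its radius, $B:=\{r<2r_0\}$, and $y_0:=E_0-\phi_0$. Then $y_0'(r)<0$ for $r>0$, $y_0(r_0)=0$, and $\phi_0=-1/r$ for $r\ge r_0$. The functions
\[
\varrho_j(y):=\int\Phi\big(y-\tfrac12|v|^2\big)\,v_1^{2j}\,dv,\qquad j=0,1,2,
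\]
are $C^1$, vanish for $y\le0$, and are positive for $y>0$. The density of the sphere is $\rho_0=\varrho_0(y_0)$.

In an axisymmetric potential, $L:=x_1v_2-x_2v_1$ is conserved. The meridional position $\xi:=(R,z)$ and velocity $\bar v:=(v_R,v_z)$ evolve under the Hamiltonian
\[
H=\tfrac12|\bar v|^2+\frac{L^2}{2R^2}+\phi(\xi).
\]
An axisymmetric distribution function $h(\xi,\bar v,L)$ has density $n/R$, where $n(\xi):=\int h\,d\bar v\,dL$.

Outside $B$ we use the Delaunay variables $(l,g,\Lambda,G)$ of a unit point mass \cite{AKN}. For fixed $L>0$, they are symplectic coordinates on the set of elliptic orbits that are neither circular nor equatorial, with $(l,g)\in\T^2$. The semimajor axis $a$, eccentricity $e$, inclination $i$ and true anomaly $\nu$ satisfy $a=\Lambda^2$, $G=\Lambda\sqrt{1-e^2}$, $\cos i=L/G$, and
\begin{equation}\label{eq:Kepler}
r=\frac{G^2}{1+e\cos\nu},\qquad z=r\sin i\,\sin(g+\nu),\qquad dl=\frac{r^2\,d\nu}{\Lambda^3G}.
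\end{equation}
If $\phi$ is close to $-1/r$, the equation $H=E$ can be solved as $\Lambda=-\cH(l,g,G;\lambda)$, where $\lambda:=(E,L)$. With $\tau:=l$ as time, $(g,G)$ evolves under the $2\pi$-periodic Hamiltonian $\cH$. Moreover,
\begin{equation}\label{eq:Liouville}
dt=|\partial_E\cH|\,d\tau,\qquad d\xi\,d\bar v\,dL=|\partial_E\cH|\,d\tau\,dg\,dG\,d\lambda .
\end{equation}

\section{Existence and Response of the Core}\label{sec:core}
The main body of our galaxy, which we call the \emph{core}, has the distribution function
\begin{equation}\label{eq:coreDF}
f_c=\Phi\big(y(x)-\tfrac12|v|^2\big)\big(1+\delta d_1L^2+\delta d_2L^4\big)1_B(x),
\end{equation}
where $d_1,d_2$ are constants and $\delta$ is small. Its density in $B$ is
\[
\varrho^\delta(R,y):=\varrho_0(y)+\delta d_1R^2\varrho_1(y)+\delta d_2R^4\varrho_2(y).
\]
In an external potential $V$, a core need not be able to rest at the origin. We therefore hold it there by a uniform force $\beta$, which will be removed in Section~\ref{sec:main}. The method of this section is that of \cite{Rein}. Let $C_{\rm ax}$ be the space of continuous axisymmetric functions on $\overline B$.

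\begin{proposition}[Response of the core]\label{prp:core}
For $(\delta,V)$ near $(0,0)$ in $\R\times C_{\rm ax}$, the system
\begin{equation}\label{eq:core}
y=E_c-\beta z-V-U[\varrho^\delta(R,y)1_B]\ \text{ in }\overline B,\qquad y(0)=y_0(0),\qquad\int_Bz\,\varrho^\delta(R,y)\,dx=0
\end{equation}
has a unique solution $(y,E_c,\beta)\in C_{\rm ax}\times\R^2$ near $(y_0,E_0,0)$. It is a $C^1$ function of $(\delta,V)$, and $\rho_c[\delta,V]:=\varrho^\delta(R,y)1_B$ has compact support in $B$.
\end{proposition}
\begin{proof}
Let $q:=\varrho_0'(y_0)$. The linearization of \eqref{eq:core} at $(y_0,E_0,0)$ is a compact perturbation of the identity, so it suffices to show that it is injective. Suppose that
\[
\eta-\gamma+\beta z+U[q\eta]=0,\qquad \eta(0)=0,\qquad \int zq\eta\,dx=0 .
\]
The function $\eta_0:=\partial_zy_0$ satisfies $\eta_0+U[q\eta_0]=0$ and $q\eta_0=\partial_z\rho_0$. Hence $\int q\eta_0=0$ and $\int zq\eta_0=-1$. Multiplying the first equation by $q\eta_0$ and integrating gives $\beta=0$. Therefore $\eta$ extends to a solution of $\Delta\eta+4\pi q\eta=0$ in $\R^3$ that tends to $\gamma$ at infinity.

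The $\ell$th Legendre component of $\eta$ is a multiple of the radial solution $u_\ell(r)\sim r^\ell$, $r\to0$. For $\ell=0$ the multiple is zero because $\eta(0)=0$, and hence $\gamma=0$. For $\ell=1$, $u_1$ is a positive multiple of $-y_0'$, and the last constraint makes the component vanish. For $\ell\ge2$,
\[
\big(r^2(u_\ell'u_1-u_\ell u_1')\big)'=\big(\ell(\ell+1)-2\big)u_\ell u_1,
\]
so $u_\ell/u_1$ is positive and increasing. Since $u_1$ is a multiple of $r^{-2}$ for $r>r_0$, the function $u_\ell$ cannot be a multiple of $r^{-\ell-1}$ there. It therefore does not decay, and this component vanishes too. The implicit function theorem now applies. The support property holds because $y_0<0$ for $r>r_0$.
\end{proof}

For $V=0$, uniqueness implies that $y$ is even in $z$ and that $\beta=0$. We write $\phi_\delta:=U[\rho_c[\delta,0]]$.

\begin{proposition}[Exterior field of the core]\label{prp:multipoles}
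For every $\kappa>0$ there are $d_1$, $d_2$ and $A_0$ such that, as $\delta\to0$,
\begin{equation}\label{eq:exterior}
\phi_\delta=-\frac1r+\delta\Big(\frac{A_0}{r}-\frac{P_2}{r^3}+\kappa^2\frac{P_4}{r^5}\Big)+o(\delta)
\end{equation}
in every $C^k$ norm on compact subsets of $\{r>2r_0\}$.
\end{proposition}
\begin{proof}
The function $\phi^{(1)}:=\partial_\delta\phi_\delta|_{\delta=0}$ is even in $z$. Its components of order $\ell\ge1$ solve
\[
\Delta\phi^{(1)}+4\pi q\phi^{(1)}=4\pi\mathsf s,\qquad \mathsf s:=d_1R^2\varrho_1(y_0)+d_2R^4\varrho_2(y_0),
\]
and equal $A_\ell r^{-\ell-1}P_\ell$ for $r>r_0$. For $\ell\ge2$, Green's formula and the previous proof show that $A_\ell$ is a nonzero multiple of $\int \mathsf s\,u_\ell P_\ell\,dx$, where $u_\ell>0$. The polynomial $R^{2j}$ has a nonzero component of order $2j$ and none of higher order. Thus $A_\ell=0$ for $\ell>4$, and the map $(d_1,d_2)\mapsto(A_2,A_4)$ is triangular and invertible. The remainder is harmonic in $\{r>2r_0\}$, which gives the convergence of all derivatives.
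\end{proof}

\section{Existence of a Lopsided Periodic Orbit}\label{sec:orbit}
The potential $\phi_\delta$ is even in $z$, but it has stable orbits that are not. They are the frozen orbits at the critical inclination known from satellite theory \cite{CDM}. We need three nondegeneracy properties of these orbits, which we verify directly. Let $H_0$ and $\cH_0$ be the Hamiltonians of Section~\ref{sec:model} for the potential $\phi_\delta$.

\begin{proposition}[A nondegenerate frozen orbit]\label{prp:orbit}
For all sufficiently small $\kappa>0$, and then all sufficiently small $\delta>0$, there are a value $\lambda_*$ and a smooth family of area-preserving charts $(q_1,q_2)\mapsto(g,G)$, depending on $\tau\in\T$ and on $\lambda$ near $\lambda_*$, in which the Hamiltonian of the flow of $\cH_0$ is
\begin{equation}\label{eq:Birkhoff}
\alpha(\lambda)I+\tfrac12b(\lambda)I^2+O(I^{5/2}),\qquad I:=\tfrac12(q_1^2+q_2^2).
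\end{equation}
With $\Gamma$ denoting the periodic orbit $\{I=0,\ \lambda=\lambda_*\}$, the following hold:
\begin{enumerate}
\item[(i)] $\alpha_*:=\alpha(\lambda_*)$ is a quadratic irrational, and $b_*:=b(\lambda_*)\ne0$.
\item[(ii)] The differential of the function $\alpha(H_0(\xi,\bar v,L),L)$ with respect to $(\bar v,L)$ vanishes nowhere on $\Gamma$.
\item[(iii)] $\Gamma$ lies in $\{R>0,\ r>8r_0\}$, and the time average of $z$ over $\Gamma$ is negative.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1. The averaged Hamiltonian.} Let $\Lambda_0:=(-2E)^{-1/2}$, and let $\phi^{(1)}$ be the bracket in \eqref{eq:exterior}. Then $\cH_0=-\Lambda_0+\delta\Lambda_0^3\phi^{(1)}+o(\delta)$, with $\phi^{(1)}$ evaluated at $\Lambda=\Lambda_0$. Let $\sH(g,G;\lambda)$ be the average of $\Lambda_0^3\phi^{(1)}$ over $l$. By \eqref{eq:Kepler}, the average of $\Lambda^3r^{-\ell-1}P_\ell$ is
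\[
\frac{G^{1-2\ell}}{2\pi}\int_0^{2\pi}(1+e\cos\nu)^{\ell-1}P_\ell\big(\sin i\,\sin(g+\nu)\big)\,d\nu .
\]
Up to a function of $\lambda$, this gives
\[
\sH=\frac{3L^2}{4G^5}-\frac1{4G^3}+\kappa^2\Big(\sH_4(G;\lambda)+\frac{15\,e^2\sin^2i\,(6-7\sin^2i)}{64\,G^7}\cos2g\Big),
\]
where $\sH_4$ is smooth and independent of $g$. The first two terms have a critical point at $G_*:=\sqrt5L$, with second derivative $3/(2G_*^5)$. At $G=G_*$ we have $\sin^2i=4/5$ and $e^2=1+10EL^2$. We work near the value of $\lambda$ for which $e=1/4$ and $a=16r_0$.

Put $G=G_*+\kappa G'$. As $\kappa\to0$, and up to a function of $\lambda$, the function $\sH/\kappa^2$ converges with all derivatives to the pendulum
\[
\frac{3}{4G_*^5}G'^2+\frac{3e^2}{40G_*^7}\cos2g .
\]
The pendulum has a nondegenerate minimum at $(g,G')=(\pi/2,0)$. In the normal form \eqref{eq:Birkhoff} at this point, the frequency is
\begin{equation}\label{eq:Omega}
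\Omega(\lambda)=\frac{3e}{\sqrt{20}\,G_*^6}=\text{const}\cdot L^{-6}\sqrt{1+10EL^2},
\end{equation}
and the second coefficient is $-3/(4G_*^5)$. For small $\kappa$, therefore, $\sH$ has a nondegenerate minimum near $(\pi/2,G_*)$. Its normal form coefficients $\bar\alpha,\bar b$ satisfy $\bar\alpha/\kappa\to\Omega$ and $\bar b\to-3/(4G_*^5)$, in $C^1$ with respect to $\lambda$.

\emph{Step 2. The periodic orbit.} Fix $\kappa$. The period map of $\cH_0$ is $\mathrm{id}+2\pi\delta X_\sH+o(\delta)$ in every $C^k$ norm, where $X_\sH$ is the Hamiltonian vector field of $\sH$. By the implicit function theorem it has an elliptic fixed point, smooth in $\lambda$, which converges to the minimum of $\sH$ as $\delta\to0$. Floquet's reduction and Birkhoff's normalization to order four \cite{AKN} give \eqref{eq:Birkhoff}, with $\alpha=\delta(\bar\alpha+o(1))$.

The divisors in this normalization are $m+k\alpha$ with $|k|\le4$, and the Taylor coefficients divided by them are $O(\delta)$. If $m\ne0$, the divisor is bounded below, so the corresponding term of the generating function is $O(\delta)$ and contributes $O(\delta^2)$ to $b$. If $m=0$, the quotient converges to the corresponding term for the autonomous Hamiltonian $\sH$. Hence $\alpha/\delta\to\bar\alpha$ and $b/\delta\to\bar b$, in $C^1$ with respect to $\lambda$. Since $\partial_E\Omega\ne0$, we can choose $\lambda_*$, as close as we wish to the value fixed in Step 1, such that (i) holds.

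\emph{Step 3. The remaining properties.} Properties (ii) and (iii) are open conditions. It therefore suffices to check them with $\Omega$ in place of $\alpha$, on the Kepler orbit with $g=\pi/2$, $\sin^2i=4/5$ and $e=1/4$. On this orbit $z=r\sin i\cos\nu$, $R>0$, and $r\ge12r_0$. The time average of $z$ is $-\frac32ae\sin i<0$, which gives (iii).

The differential in (ii) is $\big(\partial_E\Omega\,\bar v,\ \partial_L\Omega+LR^{-2}\partial_E\Omega\big)$. Its first entry vanishes only where $\bar v=0$, that is, at $\nu=0$ and $\nu=\pi$. There $R^2=r^2/5$ and $G_*^2/r=1\pm e$, so \eqref{eq:Omega} gives
\[
\frac{Le^2}{\Omega}\Big(\partial_L\Omega+\frac{L}{R^2}\partial_E\Omega\Big)=-6e^2+10EL^2+\frac{5L^4}{R^2}=-5e^2-1+(1\pm e)^2=2e(\pm1-2e).
\]
This is not zero for $e=1/4$.
\end{proof}

From now on $\kappa$, $\delta$ and $\lambda_*$ are fixed as in Proposition~\ref{prp:orbit}.

\section{Persistence and Regularity of the Patch}\label{sec:patch}
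Let $\cN\subset\{R>0,\ r>8r_0\}$ be a compact neighborhood of the projection of $\Gamma$ to the meridional plane. Let $\chi$ be a smooth function with compact support in $\{R>0,\ r>2r_0\}$ that equals one near $\cN$. We perturb the potential by smooth functions $\psi(\xi)$ that are periodic on a square containing the support of $\chi$. The Hamiltonians for the potential $\phi_\delta+\psi$ are denoted by $H_\psi$ and $\cH_\psi$.

In the charts of Proposition~\ref{prp:orbit}, which do not depend on $\psi$, let $(\theta,I)$ be canonical polar coordinates. For small $\mu>0$ set
\[
I=\mu p,\qquad\lambda=\lambda_*+\mu\omega .
\]
Let $X_\psi(\tau,\theta,p,\omega)$ be the meridional position of the point with these coordinates and with $\Lambda=-\cH_\psi$. The motion of $(\theta,p)$ has the Hamiltonian $\alpha_*p+\mu K_{\mu,\psi}$, where, after dropping a function of $\omega$,
\begin{equation}\label{eq:K}
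K_{\mu,\psi}=K_0+O(\sqrt\mu)+\mu^{-2}(\cH_\psi-\cH_0),\qquad K_0:=\tfrac12b_*\big(p-c_0(\omega)\big)^2 .
\end{equation}
Here $c_0(\omega):=-\nabla\alpha(\lambda_*)\cdot\omega/b_*$. The term $O(\sqrt\mu)$ is independent of $\psi$, and has this size in every $C^k$ norm on compact subsets of $\{p>0\}$.

By (ii), $\nabla c_0\neq0$. Choose $\omega_0$ with $c_0(\omega_0)=1$. Let $\mathcal D$ be the closed ball of radius $1/2$ about $(1,\omega_0)$ in the $(p,\omega)$ space. Let $Q$ be a closed disc about $\omega_0$, of radius at most $1/4$, on which $|c_0-1|\le1/16$.

We look for invariant tori $p=c(\omega)+\mu S_\theta(\tau,\theta,\omega)$ on which the angle $\theta+\mu W(\tau,\theta,\omega)$ turns at the constant rate $\alpha_*$. With $D:=\partial_\tau+\alpha_*\partial_\theta$, these two conditions are
\begin{equation}\label{eq:HJ}
\mathcal A_1:=DS+K-m(\omega)=0,\qquad \mathcal A_2:=DW+(1+\mu W_\theta)K_p=0,
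\end{equation}
where $K$ and $K_p$ are evaluated at $(\tau,\theta,c+\mu S_\theta,\omega)$. The rotation number is the same for all $\omega$.

\begin{proposition}[Persistence of the bounding tori]\label{prp:KAM}
For every sufficiently small $\mu>0$ there are $k_0\ge2$, $\vartheta>0$, and a smooth map $\psi\mapsto(S,W,c,m)$, defined for smooth $\psi$ with $\|\psi\|_{k_0}\le\vartheta$, such that:
\begin{enumerate}
\item[(a)] \eqref{eq:HJ} holds on $\T^2\times Q$ with $K=K_{\mu,\psi}$, and $p_\psi:=c+\mu S_\theta$ takes values in $[7/8,9/8]$.
\item[(b)] $|\cH_\psi|_k+|(S,W,c)|_k\le C_k(1+\|\psi\|_{k+k_0})$ for all $k\ge0$.
\item[(c)] For $t\in[1/3,1]$, the maps $Y^t_\psi(\tau,\theta,\omega):=X_\psi(\tau,\theta,tp_\psi,\omega)$ are submersions from $\T^2\times Q$ into $\cN$. They are as close as we wish to $Y_0^t$ in $C^1$ if $\vartheta$ is small.
\end{enumerate}
\end{proposition}
\begin{proof}
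\emph{Step 1. Solution of \eqref{eq:HJ}.} We apply Theorem~\ref{th:Hamilton} with data $(\mu,K)\in\R\times C^\infty(\T^2\times\mathcal D)$ and unknown $(S,W,c,m)$. At $(0,K_0)$ we have the solution $(0,0,c_0,0)$. Denote variations by dots, and let $Z:=D+\mu K_p\partial_\theta$. The linearized equations with right-hand side $(h_1,h_2)$ are
\begin{equation}\label{eq:lin}
Z\dot S+K_p\dot c-\dot m=h_1,\qquad Z\dot W+(1+\mu W_\theta)K_{pp}(\dot c+\mu\dot S_\theta)=h_2 .
\end{equation}
Define
\[
Z_W:=D-\frac{\mu\,DW}{1+\mu W_\theta}\,\partial_\theta,\qquad\text{so that}\qquad Z-Z_W=\frac{\mu\mathcal A_2}{1+\mu W_\theta}\,\partial_\theta .
\]
The diffeomorphism $(\tau,\theta)\mapsto(\tau,\theta+\mu W)$ conjugates $Z_W$ to $D$. Since $\alpha_*$ is a quadratic irrational, $|k_1+\alpha_*k_2|\ge C^{-1}|k|^{-1}$ for all $k\in\mathbb Z^2\setminus\{0\}$. Hence, for $u$ with zero mean over $\T^2$,
\begin{equation}\label{eq:loss}
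\|D^{-1}u\|_k\le C\|u\|_{k+1},
\end{equation}
where the norms include derivatives in $\omega$. Let $\langle h\rangle$ be the mean of $(1+\mu W_\theta)h$ over $\T^2$. Let $\cI h$ be the solution of $Z_Wu=h-\langle h\rangle$ with $\langle u\rangle=0$. The operator $\cI$ is smooth tame in $(\mu,W,h)$.

Replace $Z$ by $Z_W$ in \eqref{eq:lin}. The first equation is solved by
\begin{equation}\label{eq:Sdot}
\dot S=\cI(h_1-K_p\dot c),\qquad\dot m=\langle K_p\dot c-h_1\rangle .
\end{equation}
The second equation can then be solved for $\dot W$ with $\cI$, provided that
\begin{equation}\label{eq:cdot}
\big\langle(1+\mu W_\theta)K_{pp}(1-\mu\partial_\theta\cI K_p)\big\rangle\,\dot c=\big\langle h_2-\mu(1+\mu W_\theta)K_{pp}\,\partial_\theta\cI h_1\big\rangle .
\end{equation}
The coefficient of $\dot c$ is close to $b_*\neq0$. These formulas define a smooth tame approximate right inverse. Its error $(Z-Z_W)(\dot S,\dot W)$ is bilinear in $\mathcal A_2$ and $(h_1,h_2)$. Theorem~\ref{th:Hamilton} therefore applies. By shrinking the neighborhood to which it is applied, we can keep $c+\mu S_\theta$ as close to $c_0$ in $C^1$ as we wish.

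By \eqref{eq:K}, the point $(\mu,K_{\mu,0})$ lies in the domain of the solution map when $\mu$ is small. The function $\cH_\psi$ is defined by the scalar equation $H_\psi=E$ with $\partial_\Lambda H_\psi>0$, so it is a smooth tame function of $\psi$. This gives (a) and (b).

\emph{Step 2. The submersion property.} By continuity and compactness, it suffices to consider $\psi=0$. The map $Y_0^t$ is the projection to $\xi$ of the hypersurface $\{p=tp_0(\tau,\theta,\omega)\}$ of the five-dimensional space of $(\xi,\bar v,L)$. It is a submersion wherever the conormal of this hypersurface does not vanish on the directions $(\bar v,L)$.

In the fixed coordinates $(\tau,q_1,q_2,\lambda)$, the forms $dp$ and $d\theta$ are $O(\mu^{-1/2})$ on the hypersurface, while $d\omega=\mu^{-1}d\lambda$. Consequently,
\[
\mu\,d(p-tp_0)=-t\,\nabla_\omega p_0\cdot d\lambda+O(\sqrt\mu).
\]
Here $\nabla_\omega p_0$ is as close as we wish to $\nabla c_0=-\nabla\alpha(\lambda_*)/b_*$, and the hypersurface lies within $O(\sqrt\mu)$ of $\Gamma$. Property (ii) of Proposition~\ref{prp:orbit} now gives (c).
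\end{proof}

Fix $w\in C_c^\infty(\operatorname{int}Q)$ with $w\ge0$ and $\max w=1$. The \emph{patch} and its meridional density are
\begin{equation}\label{eq:patch}
h[\psi]:=w(\omega)\,1_{\{p<p_\psi(\tau,\theta,\omega)\}},\qquad n[\psi]:=\int h[\psi]\,d\bar v\,dL .
\end{equation}
Here the coordinates are computed with $E=H_\psi$, and $h[\psi]$ is zero outside the charts. The variable $\omega$ is conserved and the boundary $\{p=p_\psi\}$ is invariant. Hence $h[\psi]$ is constant along the measure-preserving flow of $H_\psi$, and it solves the Vlasov equation for $\phi_\delta+\psi$ in the sense of distributions.

For each $\omega$, the section $\{p<p_\psi\}$ has area $2\pi\mu c(\omega)$ in the $(g,G)$ plane, independently of $\tau$. By \eqref{eq:Liouville}, the normalized patch therefore approaches the time average over $\Gamma$ when $\mu$ and then $\vartheta$ are small. Using (iii), we fix $\mu$ and $\vartheta$ so that, for some $C>0$,
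\begin{equation}\label{eq:height}
\int z\,n[\psi]\,d\xi\le-C^{-1}\qquad\text{whenever }\|\psi\|_{k_0}\le\vartheta .
\end{equation}

The next proposition is the main estimate of the paper. Although $k_0$ may be large, the density of the patch loses only two derivatives.

\begin{proposition}[Regularity of the density of the patch]\label{prp:density}
Let $s:=k_0+6$. There is $C>0$ such that $\|n[\psi]\|_{s-2}\le C$ for all trigonometric polynomials $\psi$ with $\|\psi\|_s\le\vartheta$. Moreover, $n[\psi]$ depends continuously on $\psi$ as a distribution.
\end{proposition}
\begin{proof}
\emph{Step 1. The first variation.} Let $\zeta(p)$ be smooth, equal to one for $p\le1/2$ and to zero for $p\ge3/4$. Split $h[\psi]$ into $w\zeta$ and a remainder, and let $n_{\rm in}$ and $n_{\rm out}$ be the corresponding densities. The function $w\zeta$ depends on $\psi$ only through $E=H_0+\psi(\xi)$. Hence $n_{\rm in}(\xi)=\Xi(\xi,\psi(\xi))$ for a fixed smooth function $\Xi$. By \eqref{eq:Liouville}, for every test function $F$,
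\[
\int Fn_{\rm out}\,d\xi=\int_{\T^2\times Q}w\int_0^{p_\psi}(1-\zeta)\,F(X_\psi)\,J_\psi\,dp,\qquad J_\psi:=\mu^3|\partial_E\cH_\psi| .
\]
These formulas show that $n[\psi]$ is a smooth function of $\psi$ with values in distributions.

Differentiate in a direction $\eta$. Since $\dot\cH=\eta(X_\psi)/\partial_\Lambda H_\psi$, the variation $\dot X$ is a multiple of $\eta(X_\psi)$, and $\dot J$ is a linear combination of $\eta(X_\psi)$ and $\nabla\eta(X_\psi)$. In the terms containing $\dot X$ and $\dot J$, substitute $p=tp_\psi$. Only $t\ge1/3$ contributes, and we obtain
\begin{equation}\label{eq:ndot}
\begin{aligned}
\dot n={}&\partial_\psi\Xi(\xi,\psi)\,\eta+(Y^1_\psi)_*(wJ_\psi\dot p)\\
&+\int_{1/3}^1\Big[(Y^t_\psi)_*\big(a_t\,\eta\circ Y^t_\psi+a_t'\cdot\nabla\eta\circ Y^t_\psi\big)+\operatorname{div}\,(Y^t_\psi)_*\big(a_t''\,\eta\circ Y^t_\psi\big)\Big]dt .
\end{aligned}
\end{equation}
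The functions $a_t,a_t',a_t''$ contain the factor $w$. They are smooth expressions in $p_\psi$ and in derivatives of $\cH_\psi$ and $\psi$ of order at most two.

Finally, $\dot p=\dot c+\mu\dot S_\theta$. At a solution of \eqref{eq:HJ} we have $Z=Z_W$. Therefore $\dot S_\theta$ and $\dot c$ are given exactly by \eqref{eq:Sdot} and \eqref{eq:cdot}, with
\begin{equation}\label{eq:h12}
h_1=-\mu^{-2}\dot\cH,\qquad h_2=-\mu^{-2}(1+\mu W_\theta)\,\partial_p\dot\cH,
\end{equation}
evaluated at $p=p_\psi$.

\emph{Step 2. The estimate at one frequency.} Fix $j\ge0$, and suppose that $\|\psi\|_s\le\vartheta$ and that $\psi$ has frequencies at most $2^j$. In this step all constants are independent of $j$ and $\psi$. By Proposition~\ref{prp:KAM}(b) and the choice of $s$,
\begin{equation}\label{eq:semi}
|\psi|_{k+6}+|\cH_\psi|_{k+6}+|(S,W,c)|_{k+6}\le C_k2^{jk},\qquad k\ge0 .
\end{equation}
Call a function $u$ a \emph{coefficient} if $|u|_k\le C_k2^{jk}$ for all $k$. Say that $u$ has \emph{size} $A$ if $\|u\|_k\le C_kA2^{jk}$ for all $k$. The operator $D^{-1}$ loses at most three derivatives in the $C^k$ norms. Thus \eqref{eq:semi} and the chain rule show that all factors in \eqref{eq:Sdot}, \eqref{eq:cdot}, \eqref{eq:ndot} and \eqref{eq:h12} that do not contain $\eta$ are coefficients. So are the reciprocal of the factor of $\dot c$ in \eqref{eq:cdot}, the first derivatives of $Y^t_\psi$, and those of the map $\theta+\mu W$ and its inverse.

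Multiplication by a coefficient, averaging over $\T^2$, and composition with the last two maps preserve size. Pull-back by $Y^t_\psi$ also preserves size, and so does push-forward of functions that contain the factor $w$. Indeed, by Proposition~\ref{prp:KAM}(c), there is a fixed finite cover of $\T^2\times Q\times[1/3,1]$ with the following property. On each member, $Y^t_\psi$ together with two of the four variables $(\tau,\theta,\omega)$ forms a coordinate system with Jacobian bounded below. In these coordinates, pull-back adds two dummy variables and push-forward integrates them out. A derivative multiplies size by $2^j$. By \eqref{eq:loss}, so does the operator $\cI$.

Now let $\eta$ have size $A$. Then $h_1$ has size $A$ and $h_2$ has size $2^jA$. Hence $\partial_\theta\cI h_1$, $\dot c$ and $\dot p$ have size $2^{2j}A$. All other terms of \eqref{eq:ndot} have size $2^jA$. We conclude that
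\begin{equation}\label{eq:onefreq}
\|\dot n\|_k\le C_kA\,2^{j(k+2)},\qquad k\ge0 .
\end{equation}

\emph{Step 3. Summation.} Let $\psi$ be as in the statement. Let $\psi_j$ be its Fourier truncation to frequencies at most $2^j$, with $\psi_{-1}:=0$, and let $\eta_j:=\psi_j-\psi_{j-1}$. Then $\eta_j$ has size $c_j2^{-js}$, where $c_j:=\|\eta_j\|_s$ and $\sum_jc_j^2\le\vartheta^2$. Step 2 applies at every point of the segment from $\psi_{j-1}$ to $\psi_j$. Integrating \eqref{eq:onefreq} along this segment gives
\[
\big\|n[\psi_j]-n[\psi_{j-1}]\big\|_k\le C_kc_j2^{j(k+2-s)} .
\]
The function $n[0]$ is smooth, because $n_{\rm out}$ is an integral over $t$ of push-forwards of smooth functions by the submersions $Y_0^t$. Lemma~\ref{lem:dyadic} with $m=s-2$ completes the proof.
\end{proof}

\section{Existence of Equilibria without Equatorial Symmetry}\label{sec:main}
We first describe how the pieces fit together. If the potential is frozen at $\phi_\delta$, then the core plus a small multiple of the patch $h[0]$ solves the Vlasov equation. The mirror image of the patch under $z\mapsto-z$ is also invariant, but we leave it empty. This choice breaks the symmetry.

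The sum is not yet an equilibrium, since the patch has a field of its own. This field deforms the core, which keeps its integrals $E$ and $L$ and responds as in Section~\ref{sec:core}. It also moves the boundary of the patch. By Proposition~\ref{prp:density}, the second effect costs two derivatives, which the Poisson equation returns. A small amplitude then closes the loop.

\begin{theorem}[Existence of lopsided static equilibria]\label{th:main}
Let $f_0$ be an isotropic sphere with density $\rho_0$, and let $\epsilon_0>0$. There are uncountably many pairwise noncongruent static equilibria $f$ of \eqref{eq:VP} such that:
\begin{enumerate}
\item[(I)] $\|f-f_0\|_{L^\infty}+\|\rho-\rho_0\|_{L^\infty}<\epsilon_0$.
\item[(II)] The symmetry group of $f$ consists exactly of the isometries that fix every point of the $z$-axis. In particular, $\rho$ has no mirror plane perpendicular to this axis, no center of symmetry, and no three mutually orthogonal mirror planes.
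\end{enumerate}
\end{theorem}
\begin{proof}
The proof has four steps. The constants $\kappa$, $\delta$, $\mu$ and $\vartheta$ are chosen in this order as above, and the amplitude $\epsilon>0$ is chosen last.

\emph{Step 1. Approximate solutions.} Let $\sigma[\psi]:=2n[\psi]/R$. This is the density of the patch together with its image under $v\mapsto-v$. For an axisymmetric function $\sigma$ that is supported over $\cN$ and small in $L^2$, let
\[
\phi[\sigma]:=U\big[\rho_c[\delta,U[\sigma]]+\sigma\big].
\]
Elliptic regularity gives $\|\chi U[\sigma]\|_s\le C\|\sigma\|_{s-2}$. By Proposition~\ref{prp:core}, the density of the core differs from $\rho_c[\delta,0]$ by $O(\|\sigma\|_0)$ in $L^\infty$. The potential of this difference is harmonic near the support of $\chi$. Hence, by Proposition~\ref{prp:density},
\[
\Psi(\psi):=\chi\big(\phi[\epsilon\sigma[\psi]]-\phi_\delta\big)\qquad\text{satisfies}\qquad\|\Psi(\psi)\|_s\le C\epsilon
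\]
for all trigonometric polynomials with $\|\psi\|_s\le\vartheta$. Let $\epsilon$ be so small that $C\epsilon\le\vartheta$, and let $\Pi_N$ be the Fourier truncation to frequencies at most $N$. The map $\Pi_N\Psi$ sends the ball $\{\psi=\Pi_N\psi,\ \|\psi\|_s\le\vartheta\}$ into itself. It is continuous, because $\sigma[\psi]$ is continuous as a distribution and bounded in $H^{s-2}$. By Brouwer's theorem it has a fixed point $\psi_N$.

\emph{Step 2. The limit.} Along a subsequence, $\psi_N\to\psi$ in $C^2$, $\sigma[\psi_N]\to\sigma$ in $C^1$, and $h[\psi_N]\to h$ weakly-$*$ in $L^\infty$. Let $\phi:=\phi[\epsilon\sigma]$. Passing to the limit in $\psi_N=\Pi_N\Psi(\psi_N)$ gives $\phi=\phi_\delta+\psi$ near $\cN$. The supports of the $h[\psi_N]$ lie in a fixed compact set over $\cN$. Hence $h$ solves the Vlasov equation for $\phi$ in the sense of distributions, and so does
\[
f_p(x,v):=\epsilon\big(h(x,v)+h(x,-v)\big).
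\]
The density of $f_p$ is $\epsilon\sigma$. By \eqref{eq:height},
\begin{equation}\label{eq:offset}
\int z\,\sigma\,dx<0 .
\end{equation}
We have $0\le h\le1$, and $h=w(\omega)$ on the open set $\{p<1/2\}$ defined by the limit potential. The two terms of $f_p$ have opposite signs of $L$, so $\|f_p\|_{L^\infty}=\epsilon$.

\emph{Step 3. The auxiliary force vanishes.} Let $(y,E_c,\beta)$ solve \eqref{eq:core} with $V=U[\epsilon\sigma]$, and let $\rho_c$ be the corresponding density. Then $y=E_c-\beta z-\phi$ in $B$. The function $\varrho^\delta(R,y)\,\partial_zy$ is the $z$-derivative of a function with compact support in $B$. Therefore
\[
\int\rho_c\,\partial_z\phi\,dx=-\beta\int\rho_c\,dx .
\]
Testing the Vlasov equation for $f_p$ with $v_z$ gives $\int\sigma\,\partial_z\phi\,dx=0$. The total self-force $\int(\rho_c+\epsilon\sigma)\,\partial_z\phi\,dx$ vanishes by the symmetry of the Newtonian kernel. Hence $\beta=0$.

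It follows that $y-\frac12|v|^2=E_c-E$ in $B$, where $E=\frac12|v|^2+\phi$. Thus the function $f_c$ in \eqref{eq:coreDF} is a function of $E$ and $L$ in $B$, and it vanishes near $\partial B$. It is even in $v$, and it is nonnegative for small $\delta$. Consequently, $f:=f_c+f_p$ is a static equilibrium with density $\rho=\rho_c+\epsilon\sigma\in C^1$ and potential $\phi$. Since $\Phi$ is continuous, Assertion (I) holds when $\delta$ and then $\epsilon$ are small.

\emph{Step 4. The symmetry group.} The density is axisymmetric, so it is preserved by every isometry that fixes the $z$-axis pointwise. Conversely, let an isometry $T$ preserve $\rho$. For small $\epsilon$, the maximum of $\rho$ is attained only in $B$. Hence $T$ maps some point of $B$ into $B$, and $T(B)\subset\{r<6r_0\}$. The same holds for $T^{-1}$. Since $\sigma$ is supported in $\{r>8r_0\}$, the map $T$ preserves $\rho_c$ and $\sigma$ separately, and it fixes both centers of mass. By \eqref{eq:core}, the center of $\rho_c$ is the origin. By \eqref{eq:offset}, the center of $\sigma$ is a different point of the $z$-axis. Therefore $T$ fixes the axis pointwise, which proves Assertion (II).

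The same argument shows that a congruence between two of these equilibria maps core to core and patch to patch. It then preserves $\|f_p\|_{L^\infty}=\epsilon$. Different values of $\epsilon$ therefore give noncongruent equilibria.
\end{proof}

\begin{remark}[Relation to the symmetry theorems]
There is no conflict with \cite[Ths.~6--8]{AES}. The patch is not a function of $E$ and $L$, since it distinguishes an orbit from its mirror image, which has the same values of both. Nor is it even in $v_z$ alone. The proof also shows that the center of mass of the galaxy differs from the center of mass of its core.
\end{remark}

\begin{remark}[Sharpness of the count of derivatives]
The argument has no derivative to spare. The displacement of a torus costs one derivative for the force and one for the small divisors, which requires a badly approximable rotation number. Filling the solid region inside the tori avoids a further loss, and varying both $E$ and $L$ smooths the caustics of the individual tori.
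\end{remark}

\section{Discussion and Conclusion}\label{sec:discussion}
We have shown that an isolated static galaxy need not have the three mirror planes of a triaxial body, and need not have a center of symmetry. This answers the question in \cite{AES} in the direction opposite to the one suspected there. It also shows that the equatorial symmetry of two-integral models comes from the form of their distribution function and is not a consequence of equilibrium. Lopsided equilibria accumulate at every King model and at every polytrope with $0<k<7/2$. No central black hole, external field or rotation of the figure is needed.

The construction is a rigorous instance of the orbit superposition principle of \cite{Schw,Kandrup}. The potential is not assumed to be integrable, and the orbits of the patch are followed in the field that they help to create. As in \cite{SHL}, the freedom to change the state on a small set produces an uncountable family of discontinuous equilibria.

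The result has three limitations. The distribution function jumps across the tori that bound the patch, although the density is $C^1$ and the potential is $C^2$. The asymmetry is small, and nothing is proved about stability. Finally, the equilibria remain axisymmetric, so they keep the mirror planes that contain the axis. We use this symmetry to reduce the motion to two degrees of freedom, where KAM tori bound invariant open sets. We do not settle whether a static equilibrium can have no symmetry at all.

\end{document}
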